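\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}
\title[Wolff maximal functions without curvature]{Sharp Estimates for Variable Coefficient Wolff Maximal Functions without Cinematic Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Wolff maximal function associated to the curves $\{\Phi(x,\cdot)=r\}$ is known to be bounded on $L^3$, with a loss of $\delta^{-\epsilon}$, when $\Phi$ has cinematic curvature. We remove the curvature hypothesis and allow any number of parameters $x$. For every algebraic $\Phi$ with $\nabla_y\Phi\neq0$, the $L^p\to L^q$ norm is comparable to the lower bound given by Knapp examples if $p<q$, and exceeds it by at most a power of $\log(1/\delta)$ if $q\leq p$. For smooth $\Phi$, Knapp examples give the norm up to $\delta^{-\epsilon}$. For analytic $\Phi$ we deduce a necessary and sufficient condition for the $L^3$ estimate, which is strictly weaker than cinematic curvature. The proof uses a sequence of polynomial partitions in jet spaces of decreasing dimension.
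\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Let $\Phi$ be a smooth real function defined near $(a,b)\in\RR^d\times\RR^2$, and suppose that
\begin{equation}\label{grad}
\nabla_y\Phi(a,b)\neq0.
\end{equation}
We regard $\{y\colon\Phi(x,y)=r\}$ as a circle with center $x$ and radius $r$. After a rotation $\partial_{y_2}\Phi\neq0$, so near $b$ this circle is the graph of a function $\gamma_{x,r}(t)=h(x,r;t)$. Fix an open ball $U$ about $a$, an open interval $R$ about $\Phi(a,b)$, and a compact interval $I_0$ about $b_1$ with $|I_0|\leq1$. We take them small enough that this description is valid on a neighborhood of the closure of $U\times R\times3I_0$. For $0<\delta<1/2$ put
\[
\gamma^\delta=\{(t,y_2)\colon t\in I_0,\ |y_2-\gamma(t)|\leq\delta\},
\]
\begin{equation}\label{defM}
M_\Phi^\delta f(r)=\sup_{x\in U}\frac1\delta\int_{\gamma_{x,r}^\delta}|f|,\qquad r\in R.
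\end{equation}
Using Euclidean neighborhoods, or normalizing by their area, changes the operator norms only by constants.

For $\Phi(x,y)=|x-y|$, Wolff \cite{Wolff} proved that
\begin{equation}\label{L3}
\norm{M_\Phi^\delta f}_3\leq C_\epsilon\delta^{-\epsilon}\norm f_3\qquad\text{for every }\epsilon>0.
\end{equation}
When $d=2$ and $\Phi$ satisfies Sogge's cinematic curvature condition \cite{Sogge}, Kolasa and Wolff \cite{KW} showed that
\begin{equation}\label{KWbound}
\norm{M_\Phi^\delta f}_q\leq C\delta^{-\frac12(\frac3p-1)}\norm f_p,\qquad q\leq2p',
\end{equation}
for $p<8/3$. Under the same condition, Zahl proved \eqref{L3}, first for algebraic $\Phi$ \cite{Z1} and then for smooth $\Phi$ \cite{Z2}. Pramanik, Yang and Zahl \cite{PYZ} extended it to $C^2$ curves. The work closest to ours is \cite{Z3}. There Zahl obtained the $L^{d+1}$ estimate with loss $\delta^{-\epsilon}$ for every $d$, assuming a higher order form of cinematic curvature. Yang and Zhong \cite{YZ}, working with a closely related operator, asked whether the loss can be made logarithmic for $p\geq3$ and removed for $8/3\leq p<3$.

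All of these estimates assume that a curvature determinant does not vanish. Degenerate analytic families are studied in \cite{Nik}, which settles the qualitative question of when they admit Nikodym sets. Our aim is to find the norm of \eqref{defM} with no nondegeneracy assumption beyond \eqref{grad}.

\subsection{New Results}
The answer is expressed in terms of the simplest test functions.

\begin{definition}\label{defKnapp}
Let $0<\ell\leq|I_0|$. An interval $J\subset R$ is \emph{$(\ell,\delta)$--Knapp} if there are an interval $I\subset I_0$ of length $\ell$ and a curve $\gamma_0$ of the family with the following property: for each $r\in J$ there is $x\in U$ with $|\gamma_{x,r}-\gamma_0|\leq\delta$ on $I$. Put
\begin{equation}\label{defK}
K_{p,q}(\delta)=\sup\frac{\ell\,|J_1\cup\dots\cup J_n|^{1/q}}{(n\ell\delta)^{1/p}},
\end{equation}
where the supremum is over all $\ell$, all $n\geq1$, and all $(\ell,\delta)$--Knapp intervals $J_1,\dots,J_n$.
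\end{definition}

Let $A(\ell,\delta)$ be the supremum of the lengths of the $(\ell,\delta)$--Knapp intervals. If $p\leq q$ it suffices to take $n=1$ in \eqref{defK}, so
\begin{equation}\label{Ksimple}
K_{p,q}(\delta)=\delta^{-1/p}\sup_\ell\,\ell^{1/p'}A(\ell,\delta)^{1/q}.
\end{equation}
Given $J_1,\dots,J_n$, let $E$ be the union of the vertical $2\delta$--neighborhoods of the corresponding arcs. Then $|E|\leq4n\ell\delta$, and $M_\Phi^\delta\chi_E\geq2\ell$ on each $J_i$. Hence
\begin{equation}\label{lower}
\norm{M_\Phi^\delta}_{p\to q}\geq\tfrac12K_{p,q}(\delta).
\end{equation}
Our main result reverses this inequality. A function is called \emph{algebraic} if it is smooth and has a semi-algebraic graph.

\begin{theorem}\label{thmAlg}
Let $\Phi$ be algebraic and satisfy \eqref{grad}, and let $1<p,q<\infty$. If $p<q$, then
\begin{equation}\label{offdiag}
\norm{M_\Phi^\delta}_{p\to q}\leq CK_{p,q}(\delta).
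\end{equation}
If $q\leq p$, then
\begin{equation}\label{diag}
\norm{M_\Phi^\delta}_{p\to q}\leq C(\log1/\delta)^{C_\Phi}K_{p,q}(\delta).
\end{equation}
The constants do not depend on $\delta$, and $C_\Phi$ does not depend on $p$ or $q$.
\end{theorem}

\begin{theorem}\label{thmSmooth}
Let $\Phi$ be smooth and satisfy \eqref{grad}, and let $1<p,q<\infty$. Then $\norm{M_\Phi^\delta}_{p\to q}\leq C_\epsilon\delta^{-\epsilon}K_{p,q}(\delta)$ for every $\epsilon>0$.
\end{theorem}

These theorems let us decide exactly when an estimate of the form \eqref{L3} holds. Write
\[
G_{x,r}(t)=(\nabla_x\Phi)\big(x,(t,\gamma_{x,r}(t))\big)\in\RR^d.
\]
We say that $\Phi$ satisfies $(\mathrm C_p)$ if there is $c>0$ such that
\begin{equation}\tag{$\mathrm C_p$}
\sup_{t\in I}|1-\xi\cdot G_{x,r}(t)|\geq c|I|^{p-1}
\end{equation}
for all $(x,r)\in U\times R$, all $\xi\in\RR^d$, and all intervals $I\subset I_0$.

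\begin{theorem}\label{thmCrit}
Let $\Phi$ be real analytic and satisfy \eqref{grad}, and let $1<p<\infty$.
\begin{enumerate}
\item[(i)] If $(\mathrm C_p)$ holds, then $\norm{M_\Phi^\delta}_{p\to p}\leq C_\epsilon\delta^{-\epsilon}$ for every $\epsilon>0$. If $\Phi$ is also algebraic, then $\norm{M_\Phi^\delta}_{p\to p}\leq C(\log1/\delta)^{C_\Phi}$.
\item[(ii)] If $(\mathrm C_p)$ fails, then $\norm{M_\Phi^\delta}_{p\to p}\geq c\delta^{-c}$ for some $c>0$.
\end{enumerate}
Moreover, there is $p_\Phi\in\mathbb Q\cup\{\infty\}$ such that $(\mathrm C_p)$ holds if and only if $p\geq p_\Phi$.
\end{theorem}

\begin{corollary}\label{corL3}
An algebraic $\Phi$ satisfying \eqref{grad} obeys \eqref{L3} if and only if it satisfies $(\mathrm C_3)$. In that case $\delta^{-\epsilon}$ may be replaced by a power of $\log(1/\delta)$, and \eqref{KWbound} holds for all $1<p<3$.
\end{corollary}

\begin{remark}
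Cinematic curvature implies $(\mathrm C_3)$, but not conversely (Examples \ref{exCin} and \ref{exFlat}). Thus Corollary \ref{corL3} weakens the hypothesis and strengthens the conclusion of \cite[Theorem 1]{Z1}. It also answers, for algebraic $\Phi$, the analogues of the two questions from \cite{YZ}.
\end{remark}

\begin{remark}
Inequality \eqref{offdiag} can fail when $p=q$ (Example \ref{exLog}), so some logarithm is needed in \eqref{diag}. We do not obtain its optimal power; see Conjecture \ref{conj}.
\end{remark}

\subsection{Proof Sketch}
Theorems \ref{thmAlg} and \ref{thmSmooth} follow from a covering lemma: the set where $M_\Phi^\delta\chi_E>\lambda$ is covered by roughly $X=|E|/(\lambda\delta)$ Knapp intervals, with $\ell$ roughly $\lambda$. The losses are powers of $\log 2X$ and do not otherwise involve $\delta$. This is why they disappear when $p<q$.

To prove the lemma, we sort pairs of curves through a point by the sizes of the derivatives of their difference. These sizes determine a Newton polygon. For each side of the polygon, of slope $k$, we lift the curves to the space of $(k-1)$--jets and take one polynomial partition. Its degree is the ratio of the scales at the two ends of the side. After a short part of each curve is discarded, both members of a pair are assigned to a common cell. The pair itself supplies the nondegeneracy needed for this step, so none is required of the family. Finally, a quasi-convex decomposition relates the distance between two jets to the number of Knapp intervals between their radii.

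Several ingredients come from earlier work. Tangencies were counted by lifting to jet space in \cite{ESZ,Z3}, and a descent through orders of tangency appears in \cite{PYZ,Z3}. Polynomial partitioning is due to Guth and Katz \cite{GK}. Averaging B\'ezout's theorem over the translates of a curve follows Guth \cite{G1}. The chain argument in Lemma \ref{lemCell} is a form of Christ's method of refinements \cite{Christ}.

\section{Definitions and Initial Reductions}
We write $X\lesssim Y$ for $X\leq CY$, and $X\sim Y$ if $X\lesssim Y\lesssim X$. Logarithms are to base $2$. The facts we quote from real algebraic geometry are stated in Appendix \ref{app}.

\begin{definition}
Let $U\subset\RR^d$, let $R$ be a bounded interval, and let $I_0$ be a compact interval with $|I_0|\leq1$. Let $h\colon U\times R\times3I_0\to\RR$ be continuous, and smooth in the last variable. For integers $N,B\geq1$, the family of curves $\gamma_{x,r}=h(x,r;\cdot)$ is \emph{$(N,B)$--tame} if the graph of $h$ is semi-algebraic of complexity at most $B$, and every difference $\phi$ of two curves satisfies
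\begin{equation}\label{tame}
|\phi^{(N+1)}(t)|\leq B\max_{0\leq j\leq N}|\phi^{(j)}(t)|,\qquad t\in3I_0.
\end{equation}
We define $M^\delta$, Knapp intervals and $K_{p,q}$ for such a family by \eqref{defM} and Definition \ref{defKnapp}.
\end{definition}

An algebraic $\Phi$ gives a tame family. Indeed, $h$ is then algebraic, hence analytic. Put $g(u,u',t)=h(u;t)-h(u';t)$. The ring of analytic germs at a point is Noetherian. So near each point there is $N_0$ such that $\partial_t^{N_0+1}g$ is a combination of $g,\dots,\partial_t^{N_0}g$ with analytic coefficients. Differentiating, the same is true of every higher derivative in $t$. Compactness now gives \eqref{tame} for some $N$ and $B$.

Sections \ref{secAlg}--\ref{secCount} prove the following lemma. Its constants depend only on $d$, $N$ and $B$.

\begin{lemma}[Covering lemma]\label{lemCover}
Consider an $(N,B)$--tame family. Let $E\subset\RR^2$ have finite measure, let $\lambda>0$, and suppose that $F=\{r\colon M^\delta\chi_E(r)>\lambda\}$ is nonempty, so that $X=|E|/(\lambda\delta)\geq1$. Then there are $\ell\leq|I_0|$ and $n$ with
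\[
\ell\sim\lambda(\log2X)^{-N},\qquad n\lesssim X(\log2X)^{2N},
\]
such that $|F|\leq\sup|J_1\cup\dots\cup J_n|$, the supremum being over $(\ell,\delta/4)$--Knapp intervals.
\end{lemma}

\begin{proof}[Proof of \eqref{offdiag}, assuming Lemma \ref{lemCover}]
Write $K=K_{p,q}(\delta)$. By \eqref{Ksimple}, we have $A(\ell,\delta)\leq K^q\delta^{q/p}\ell^{-q/p'}$. Since $q/p>1$ and $X\geq1$,
\[
|F|\leq nA(\ell,\delta)\lesssim X(\log2X)^CK^q\delta^{q/p}\lambda^{-q/p'}\lesssim X^{q/p}K^q\delta^{q/p}\lambda^{-q/p'}=\frac{K^q|E|^{q/p}}{\lambda^q}.
\]
Thus $M_\Phi^\delta$ is of restricted weak type $(p,q)$, with constant $O(K_{p,q}(\delta))$, whenever $1<p<q$.

Now vary $(p,q)$ while keeping $\theta=q/p'$ fixed. The point $(1/p,1/q)$ moves along a line, on which
\[
K_{p,q}(\delta)=\delta^{-1}S^{1/q},\qquad S=\delta^\theta\sup_\ell\ell^\theta A(\ell,\delta).
\]
Multiply the operator by $\delta$ and the measure on $R$ by $1/S$. The restricted weak type constants are then $O(1)$ at two nearby points of the line, one on each side of the given point. The off-diagonal Marcinkiewicz theorem \cite[Theorem 1.4.19]{Graf} gives a bound from $L^p$ to $L^{q,p}\subset L^q$. Undoing the normalization gives \eqref{offdiag}.
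\end{proof}

\begin{proof}[Proof of \eqref{diag} and Theorem \ref{thmSmooth}, assuming Lemma \ref{lemCover}]
For any tame family, the lemma and \eqref{defK} give
\begin{equation}\label{rwt}
\lambda|\{M^\delta\chi_E>\lambda\}|^{1/q}\lesssim(\log2X)^{2N}K_{p,q}(\delta/4)|E|^{1/p}.
\end{equation}
Let $K=K_{p,q}(\delta)$ be the Knapp constant of $\Phi$, let $L=\log(1/\delta)$, and let $T=2/(p-1)$. We may assume that all sets and functions are supported in a fixed bounded box. We claim that
\begin{equation}\label{rwt2}
\lambda|\{M_\Phi^\delta\chi_E>\lambda\}|^{1/q}\lesssim\mathcal LK|E|^{1/p},\qquad\lambda\geq\delta^{T+2},
\end{equation}
with $\mathcal L=L^{2N}$ if $\Phi$ is algebraic, and with $\mathcal L=C_\epsilon\delta^{-\epsilon}$ if $\Phi$ is smooth. The algebraic case follows from \eqref{rwt}, because $\log2X\lesssim L$ and $K_{p,q}(\delta/4)\leq4K$.

In the smooth case, fix $\eta>0$ and put $N=\lceil2/\eta\rceil$. We may assume that $\delta$ is small. Use a grid to cut $U\times R\times I_0$ into $O(\delta^{-(d+2)\eta})$ products $U'\times R'\times I'$ of diameter $O(\delta^\eta)$. On each piece, replace $h$ by a Taylor polynomial of degree $N$. The error is $O(\delta^2)$, hence at most $\delta/4$. Each resulting family is $(N,B)$--tame, with $B$ depending only on $N$ and $d$. Its $(\ell,\delta/2)$--Knapp intervals are $(\ell,\delta)$--Knapp for $\Phi$. Also, $M_\Phi^\delta$ is at most twice the sum of the operators $M^{2\delta}$ of these families. So \eqref{rwt} gives \eqref{rwt2} with $\mathcal L=\delta^{-2(d+2)\eta}L^{2N}$, and we take $\eta$ small.

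It remains to pass to strong type. As $h$ is Lipschitz in $r$, short intervals of length $\sim\delta$ are $(|I_0|,\delta)$--Knapp. Hence $K\gtrsim\delta$. Let $f\geq0$ with $\norm f_p=1$. The part of $f$ where $f>\delta^{-T}$ has $L^1$ norm at most $\delta^2$. So this part, and the part where $f\leq\delta$, contribute $O(\delta)$ to $M_\Phi^\delta f$. The rest is dominated by $O(L)$ functions $2^j\chi_{E_j}$ with $2^j\lesssim\delta^{-T}$ and $2^j|E_j|^{1/p}\lesssim1$. Summing \eqref{rwt2} over dyadic $\lambda$ between $\delta^{T+2}$ and $2$, we get
\[
\norm{M_\Phi^\delta\chi_{E_j}}_q\lesssim\delta^{T+2}+L\mathcal LK|E_j|^{1/p}.
\]
Therefore $\norm{M_\Phi^\delta f}_q\lesssim L^2\mathcal LK$. This proves Theorem \ref{thmSmooth}, and \eqref{diag} with $C_\Phi=2N+2$.
\end{proof}

\section{Algebraic Considerations}\label{secAlg}
Until the end of Section \ref{secCount}, all curves belong to a fixed $(N,B)$--tame family. Put
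\[
\norm\phi_{t,s}=\max_{0\leq j\leq N}s^j|\phi^{(j)}(t)|.
\]

\begin{lemma}\label{lemTaylor}
Let $\phi$ be a difference of two curves, let $t\in I_0$, and let $0<s\leq|I_0|$. Then $\tilde\phi(\tau)=\phi(t+s\tau)$ satisfies, for $|\tau|\leq1$,
\[
\max_{0\leq j\leq N}|\tilde\phi^{(j)}(\tau)|\lesssim\norm\phi_{t,s},\qquad|\tilde\phi^{(N+1)}(\tau)|\lesssim s\norm\phi_{t,s}.
\]
\end{lemma}
\begin{proof}
Since $s\leq1$, \eqref{tame} gives $|\tilde\phi^{(N+1)}|\leq Bs\max_{j\leq N}|\tilde\phi^{(j)}|$. Apply Gronwall's inequality to the vector $(\tilde\phi,\dots,\tilde\phi^{(N)})$.
\end{proof}

In the rest of this section and in the next, $H\geq2$ is a constant on which other constants may depend. It is chosen in Section \ref{secCount}. Given $1\leq k\leq N$ and $s,\sigma>0$, we define the \emph{lift} of a function $\gamma$ by
\[
\hat\gamma(t)=\sigma^{-1}\big(\gamma(t),s\gamma'(t),\dots,s^{k-1}\gamma^{(k-1)}(t)\big)\in\RR^k.
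\]

\begin{lemma}\label{lemJac}
There are constants $\ell_0,c_0>0$ with the following property. Let $\phi$ be a difference of two curves, let $t\in I_0$ and $s\leq\min(\ell_0,|I_0|)$, and suppose that
\[
\norm\phi_{t,s}\leq2H\sigma,\qquad s^k|\phi^{(k)}(t)|\geq\sigma/2.
\]
Then there is a cube $Q\subset[-1,1]^k$ such that the map
\[
\Psi(\tau_1,\dots,\tau_k)=\sum_{i=1}^k\hat\phi(t+s\tau_i)
\]
sends every subset of $Q$ of measure at least $|Q|/2$ onto a set of measure at least $c_0$.
\end{lemma}
\begin{proof}
For $g\in C^k([-1,1])$ let $\Psi_g(\tau)=\sum_i(g,\dots,g^{(k-1)})(\tau_i)$. Then $\Psi=\Psi_{\tilde\phi/\sigma}$. Let $\mathcal P$ be the compact set of polynomials $g$ of degree at most $N$ with $\max_j|g^{(j)}(0)|\leq2H$ and $|g^{(k)}(0)|\geq1/2$.

If $g\in\mathcal P$, then $g',\dots,g^{(k)}$ are nonzero and have distinct degrees, so they are linearly independent. Hence $\det D\Psi_g=\det(g^{(j)}(\tau_i))_{i,j=1}^k$ is nonzero at some point of $(-1,1)^k$. A $C^1$ map on a cube is injective if its derivative stays close enough to one invertible matrix. So there are a cube $Q_g$ and $\epsilon_g>0$ such that, whenever $\norm{g_1-g}_{C^k}<\epsilon_g$, the map $\Psi_{g_1}$ is injective on $Q_g$ and $|\det D\Psi_{g_1}|\geq\epsilon_g$ there.

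Cover $\mathcal P$ by finitely many $C^k$ balls with centers $g$ and radii $\epsilon_g/2$. By Lemma \ref{lemTaylor}, $\tilde\phi/\sigma$ is within $O(s)$ in $C^k$ of its Taylor polynomial of degree $N$ at $0$, which lies in $\mathcal P$. If $\ell_0$ is small, then $\tilde\phi/\sigma$ is within $\epsilon_g$ of one of the centers $g$. Take $Q=Q_g$, and let $c_0$ be the least of the finitely many numbers $\epsilon_g|Q_g|/2$.
\end{proof}

\begin{definition}
Let $\mathcal G$ be a finite collection of curves. A \emph{marked set} is a finite measure space $(Z,\omega)$ with measurable maps $z\mapsto t_z\in I_0$ and $z\mapsto\gamma_z\in\mathcal G$.
\end{definition}

\begin{lemma}[Cell decomposition]\label{lemCell}
Let $Z$ be a marked set. Let $1\leq k\leq N$, $0<s\leq\min(\ell_0,|I_0|)$, $\sigma>0$ and $D\geq1$. Then there are
\begin{itemize}
\item finitely many sets $Z_\Omega\subset Z$, each with $\omega(Z_\Omega)\lesssim D^{-k-1}\omega(Z)$;
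\item for each $\gamma\in\mathcal G$, a set $\mathcal O(\gamma)$ of $O(D)$ indices $\Omega$, and a set $T(\gamma)\subset I_0$ with $|T(\gamma)|\lesssim Ds$;
\end{itemize}
with the following property. Suppose that $z\in Z$ and $\gamma,\gamma_*\in\mathcal G$ satisfy
\begin{equation}\label{pair}
\begin{gathered}
\norm{\gamma-\gamma_z}_{t_z,s}\leq H\sigma,\qquad\norm{\gamma_*-\gamma_z}_{t_z,s}\leq H\sigma,\\
s^k|(\gamma-\gamma_*)^{(k)}(t_z)|\geq\sigma/2,
\end{gathered}
\end{equation}
and that $t_z\notin T(\gamma)\cup T(\gamma_*)$. Then $z\in Z_\Omega$ for some $\Omega\in\mathcal O(\gamma)\cap\mathcal O(\gamma_*)$.
\end{lemma}
\begin{proof}
If $\omega(Z)=0$, a single set $Z_\Omega=Z$ will do, so assume $\omega(Z)>0$. Write $I_z=[t_z-s,t_z+s]$. By Lemma \ref{lemTaylor}, there is $C_1$ such that $\norm{\gamma-\gamma_z}_{t_z,s}\leq H\sigma$ implies $|\hat\gamma-\hat\gamma_z|\leq C_1$ on $I_z$. Let $\rho=1+4kC_1$, and let $\mathbb B\subset\RR^k$ be the ball of radius $\rho$ about $0$. The prisms
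\[
\Pi_z=\{(t,v)\in I_z\times\RR^k\colon|v-\hat\gamma_z(t)|\leq\rho+C_1\}
\]
have volume $\sim s$. Apply Theorem \ref{thmPart} to $W=s^{-1}\int_Z\chi_{\Pi_z}\,d\omega(z)$. We obtain a polynomial $P\neq0$ of degree at most $D$. The complement of its zero set in $\RR^{k+1}$ is a disjoint union of open cells $\Omega$, each with $\int_\Omega W\lesssim D^{-k-1}\omega(Z)$. Put
\[
Z_\Omega=\{z\colon|\Omega\cap\Pi_z|\geq c_0s\}.
\]
Then $c_0\,\omega(Z_\Omega)\leq\int_\Omega W$, as required.

For $w\in\mathbb B$, let $\Gamma(\gamma,w)$ be the graph of $\hat\gamma+w$ over $3I_0$. For almost every $w$ it is not contained in $\{P=0\}$. By Lemma \ref{lemBez} it then meets $\{P=0\}$ in $O(D)$ points, and so it meets $O(D)$ cells. Therefore
\[
\mathcal O(\gamma)=\big\{\Omega\colon|\{w\in\mathbb B\colon\Gamma(\gamma,w)\cap\Omega\neq\emptyset\}|\geq c_0\big\}
\]
has $O(D)$ elements. Let $\mathbb B_1$ be the unit ball of $\RR^k$ and put $\eta=|\mathbb B_1|/(4k+2)$. Let $T(\gamma)$ be the set of $t\in I_0$ for which
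\[
\big|\{w\in\mathbb B\colon\Gamma(\gamma,w)\text{ meets }\{P=0\}\text{ above }[t-s,t+s]\}\big|\geq\eta.
\]
By Fubini's theorem, $\eta|T(\gamma)|\lesssim Ds$.

Now take $z,\gamma,\gamma_*$ as in the statement. Call $w\in\mathbb B$ \emph{good for $\gamma$} if the arc of $\Gamma(\gamma,w)$ above $I_z$ avoids $\{P=0\}$. That arc then lies in a single cell, which we denote by $\Omega(w)$. Define $\Omega_*(w)$ in the same way for $\gamma_*$. For each of the two curves, the $w$ that are not good have measure less than $\eta$.

Put $\psi(\tau)=(\hat\gamma-\hat\gamma_*)(t_z+s\tau)$, so that $|\psi|\leq2C_1$ on $[-1,1]$. The curves $\Gamma(\gamma,w)$ and $\Gamma(\gamma_*,w+\psi(\tau))$ meet above $t_z+s\tau$. Hence
\begin{equation}\label{link}
\Omega(w)=\Omega_*(w+\psi(\tau))\qquad\text{whenever both sides are defined.}
\end{equation}
Let $Q$ and $\Psi$ be given by Lemma \ref{lemJac} for $\phi=\gamma-\gamma_*$ and $t=t_z$. For $w_0\in\mathbb B_1$ and $\tau\in Q$, define
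\[
w_i^*=w_{i-1}+\psi(\tau_i),\qquad w_i=w_i^*-\psi(0),\qquad i=1,\dots,k.
\]
All these points lie in $\mathbb B$. Call $(w_0,\tau)$ \emph{successful} if $w_0,\dots,w_k$ are good for $\gamma$ and $w_1^*,\dots,w_k^*$ are good for $\gamma_*$.

For fixed $\tau$, each of the $2k+1$ points is a fixed translate of $w_0$. So the unsuccessful $w_0$ have measure at most $(2k+1)\eta=|\mathbb B_1|/2$. It follows that some $w_0$ is successful for at least half of all $\tau\in Q$. Put $\Omega=\Omega(w_0)$. For those $\tau$, repeated use of \eqref{link} gives $\Omega(w_k)=\Omega_*(w_k^*)=\Omega$. Moreover,
\[
w_k=w_0-k\psi(0)+\Psi(\tau),\qquad w_k^*=w_k+\psi(0).
\]
By Lemma \ref{lemJac}, the sets $\{w\colon\Omega(w)=\Omega\}$ and $\{w\colon\Omega_*(w)=\Omega\}$ both have measure at least $c_0$. Thus $\Omega\in\mathcal O(\gamma)\cap\mathcal O(\gamma_*)$. The arcs above $I_z$ coming from the first set lie in $\Omega\cap\Pi_z$ and fill a volume of at least $2c_0s$. Thus $z\in Z_\Omega$.
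\end{proof}

\section{Tangency Types and their Newton Polygons}
Fix $0<\ell\leq\min(\ell_0,|I_0|)$. A \emph{type} is a vector $\mathbf e=(e_1,\dots,e_N)$ with all $e_j\geq1$. We put $e_0=1$ and $e=\max_je_j$.

\begin{definition}
Let $z$ be a point of a marked set. A pair $\gamma,\gamma_*\in\mathcal G$ is \emph{$\mathbf e$--tangent at $z$} if
\[
\ell^j|(\gamma-\gamma_z)^{(j)}(t_z)|\leq He_j\delta,\qquad\ell^j|(\gamma_*-\gamma_z)^{(j)}(t_z)|\leq He_j\delta
\]
for $0\leq j\leq N$, and
\[
\ell^j|(\gamma-\gamma_*)^{(j)}(t_z)|\geq e_j\delta/2\qquad\text{whenever }e_j>1.
\]
\end{definition}

\begin{lemma}\label{lemType}
Let $Z$ be a marked set and $\mathbf e$ a type. For each $\gamma\in\mathcal G$ there are sets $T(\gamma)\subset I_0$ and $Z(\gamma)\subset Z$ with
\[
|T(\gamma)|\lesssim\ell,\qquad\omega(Z(\gamma))\lesssim\omega(Z)/e,
\]
such that if $\gamma,\gamma_*$ are $\mathbf e$--tangent at $z$, then $t_z\in T(\gamma)\cup T(\gamma_*)$ or $z\in Z(\gamma)$.
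\end{lemma}
\begin{proof}
If $e=1$, take $Z(\gamma)=Z$. Otherwise consider
\[
\sigma(s)=\delta\max_{0\leq j\leq N}e_j(s/\ell)^j,\qquad0<s\leq\ell.
\]
This function equals $\delta$ for small $s$ and $e\delta$ at $s=\ell$, and $\log\sigma$ is convex and piecewise linear in $\log s$. So there are scales $\ell=s_0>s_1>\dots>s_m$ and integers $N\geq k_1>\dots>k_m\geq1$ such that
\[
\sigma(s)=\delta e_{k_i}(s/\ell)^{k_i}\quad\text{on }[s_i,s_{i-1}],\qquad\sigma(s_m)=\delta.
\]
For $1\leq i\leq m$ we have $s_i<\ell$ and $\sigma(s_i)\geq\delta$, which forces $e_{k_i}>1$. Consequently an $\mathbf e$--tangent pair satisfies \eqref{pair} with $(k,s,\sigma)=(k_i,s_i,\sigma(s_i))$. Put $D_i=s_{i-1}/s_i$. Then
\begin{equation}\label{degrees}
D_1\cdots D_i=\ell/s_i,\qquad\prod_{i=1}^mD_i^{k_i}=\frac{\sigma(s_0)}{\sigma(s_m)}=e.
\end{equation}

We construct $m$ generations of subsets of $Z$, and assign some of them to each curve. Generation $0$ is $Z$ itself, assigned to every curve. To each set $Z'$ of generation $i-1$, apply Lemma \ref{lemCell} with parameters $k_i,s_i,\sigma(s_i),D_i$. This gives sets $Z'_\Omega$, $\mathcal O_{Z'}(\gamma)$ and $T_{Z'}(\gamma)$. The sets $Z'_\Omega$ form generation $i$. We assign $Z'_\Omega$ to $\gamma$ if $Z'$ is assigned to $\gamma$ and $\Omega\in\mathcal O_{Z'}(\gamma)$. Each curve is assigned $O(D_1\cdots D_i)$ sets of generation $i$.

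Let $T(\gamma)$ be the union of the sets $T_{Z'}(\gamma)$, over all $Z'$ of generations $0,\dots,m-1$ assigned to $\gamma$. Let $Z(\gamma)$ be the union of the sets of generation $m$ assigned to $\gamma$. By \eqref{degrees},
\[
|T(\gamma)|\lesssim\sum_{i=1}^m\frac\ell{s_{i-1}}D_is_i=m\ell,\qquad\omega(Z(\gamma))\lesssim\omega(Z)\prod_{i=1}^mD_i\cdot D_i^{-k_i-1}=\frac{\omega(Z)}e.
\]
Suppose that $\gamma,\gamma_*$ are $\mathbf e$--tangent at $z$ and that $t_z\notin T(\gamma)\cup T(\gamma_*)$. By Lemma \ref{lemCell} and induction on $i$, the point $z$ lies in a set of generation $i$ assigned to both curves. Taking $i=m$ gives $z\in Z(\gamma)$.
\end{proof}

\section{Counting Incidences}\label{secCount}
We now sum over types. The bound below holds for curves whose order is controlled by the distance between their jets.

\begin{proposition}\label{propInc}
Let $C_0\geq1$, put $H=6C_0(N+1)$, and let $0<\ell\leq\min(\ell_0,|I_0|)$. Let $\gamma_1,\dots,\gamma_n$ be curves, and let $Y_i\subset\gamma_i^\delta$ be measurable. Suppose that
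\begin{equation}\label{order}
|i-j|\leq C_0\big(1+\delta^{-1}\norm{\gamma_i-\gamma_j}_{t,\ell}\big)\qquad\text{whenever }(t,y_2)\in Y_i\cap Y_j.
\end{equation}
Then
\[
\sum_i|Y_i|\lesssim(\log2n)^Nn\ell\delta+(\log2n)^{2N}\Big|\bigcup_iY_i\Big|.
\]
\end{proposition}
\begin{proof}
Put $Y=\bigcup Y_i$, $\mathcal I=\sum|Y_i|$ and $m=\sum\chi_{Y_i}$. A \emph{triple} is $(y,i,j)$ with $y=(t,y_2)\in Y_i\cap Y_j$, where $i=j$ is allowed. Give the triples the measure $\pi$ with density $1/m(y)$. Its total mass is $\mathcal I$. For any sets $V_i\subset\RR^2$,
\begin{equation}\label{marginal}
\pi\{y\in V_i\}=\pi\{y\in V_j\}=\sum_i|V_i\cap Y_i|.
\end{equation}
Write $\phi=\gamma_i-\gamma_j$. The type of a triple is defined by letting $e_k$ be the least of the numbers $1,2,4,\dots$ with $\ell^k|\phi^{(k)}(t)|\leq e_k\delta$.

\emph{Step 1: large types.} Suppose that $e_k>n^N$ for some $k$. Then
\[
|\phi(t)|\leq2\delta,\qquad\ell^k|\phi^{(k)}(t)|>n^N\delta/2.
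\]
For fixed $i,j,k$, these conditions confine $t$ to $O(1)$ intervals. Apply the mean value theorem to a $k$--th finite difference of $\phi$ on one of them. This shows that its length is $O(\ell n^{-N/k})=O(\ell/n)$. Since $m\geq1$ on $Y$, all such triples together have mass $O(n^2\cdot\delta\ell/n)=O(n\ell\delta)$. The number $\Theta$ of remaining types is $O((\log2n)^N)$.

\emph{Step 2: grouping the curves through a point.} Fix a remaining type $\mathbf e$, and let $\pi(\mathbf e)$ be the mass of the triples of this type. For $y=(t,y_2)\in Y_i$ put
\[
v(y,i)=\Big(\frac ie,\ \frac{\ell\gamma_i'(t)}{e_1\delta},\ \dots,\ \frac{\ell^N\gamma_i^{(N)}(t)}{e_N\delta}\Big)\in\RR^{N+1}.
\]
A triple of type $\mathbf e$ has $\norm\phi_{t,\ell}\leq2e\delta$. By \eqref{order}, $v(y,i)$ and $v(y,j)$ then differ by at most $3C_0$ in each coordinate. A randomly translated grid of cubes of side $H$ separates two such points with probability at most $1/2$. We may therefore fix a grid such that the triples of type $\mathbf e$ with $v(y,i)$ and $v(y,j)$ in a common cube have mass at least $\pi(\mathbf e)/2$.

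For $y\in Y$ and a grid cube $Q$, let $m(y,Q)$ be the number of $i$ with $y\in Y_i$ and $v(y,i)\in Q$. Call $(y,Q)$ \emph{heavy} if $m(y,Q)\geq m(y)/(4\Theta)$, and \emph{light} otherwise. The triples whose common cube is light have mass at most
\[
\int_Y\sum_{Q\colon(y,Q)\text{ light}}\frac{m(y,Q)^2}{m(y)}\,dy\leq\frac{\mathcal I}{4\Theta}.
\]

\emph{Step 3: heavy cubes.} The first coordinate of the grid divides $\{1,\dots,n\}$ into blocks $\mathcal G$, each with $O(e)$ elements. Let $Z_{\mathcal G}$ be the set of heavy pairs $(y,Q)$ for which $Q$ lies over the block $\mathcal G$. Let $\omega$ be the product of Lebesgue and counting measure. Each $y$ has at most $4\Theta$ heavy cubes, so
\[
\sum_{\mathcal G}\omega(Z_{\mathcal G})\leq4\Theta|Y|.
\]
Mark $z=(y,Q)$ with the first coordinate $t$ of $y$, and with the curve of least index among those counted by $m(y,Q)$. Apply Lemma \ref{lemType} to $Z_{\mathcal G}$ and the curves indexed by $\mathcal G$.

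Consider a triple $(y,i,j)$ of type $\mathbf e$ whose common cube $Q$ is heavy. By construction, $\gamma_i$ and $\gamma_j$ are $\mathbf e$--tangent at $(y,Q)$. So $t\in T(\gamma_i)$, or $t\in T(\gamma_j)$, or $y$ lies in the projection of $Z(\gamma_i)$ to the plane. By \eqref{marginal}, the mass of these triples is
\[
\lesssim n\ell\delta+\sum_{\mathcal G}\#\mathcal G\,\frac{\omega(Z_{\mathcal G})}e\lesssim n\ell\delta+\Theta|Y|.
\]
We have shown that $\pi(\mathbf e)\leq\mathcal I/(2\Theta)+O(n\ell\delta+\Theta|Y|)$. Sum over the $\Theta$ types and add the contribution of Step 1. This gives $\mathcal I\leq\mathcal I/2+O(\Theta n\ell\delta+\Theta^2|Y|)$, and the proposition follows.
\end{proof}

Call a set of radii \emph{$\ell$--separated} if no $(\ell,\delta/4)$--Knapp interval contains two of them. The next lemma shows that separation gives \eqref{order} on a fixed proportion of the incidences.

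\begin{lemma}\label{lemOrder}
There is $C_0\geq1$, depending only on $d,N,B$, with the following property. Let $0<\ell\leq|I_0|$, let $r_1<\dots<r_n$ be $\ell$--separated, let $\gamma_i=\gamma_{x_i,r_i}$, and let $E\subset\RR^2$ be measurable. Then there are sets $Y_i\subset E\cap\gamma_i^\delta$ that satisfy \eqref{order} and $\sum|Y_i|\gtrsim\sum|E\cap\gamma_i^\delta|$.
\end{lemma}
\begin{proof}
Choose $\eta>0$ with $\eta(r_n-r_1)\leq\delta$. For $u=(x,r)\in U\times R$ put
\[
\zeta_u(t)=\big(\gamma_u(t),\ell\gamma_u'(t),\dots,\ell^N\gamma_u^{(N)}(t),\eta r\big)\in\RR^{N+2},
\]
and write $\zeta_i=\zeta_{(x_i,r_i)}$. The set $S=\{(t,\zeta_u(t))\colon t\in I_0,\ u\in U\times R\}$ is semi-algebraic of bounded complexity. By Theorem \ref{thmKP}, it is a disjoint union of $O(1)$ semi-algebraic sets $S^\kappa$ whose fibers $S_t^\kappa$ are $O(1)$--quasi-convex. Put
\[
Y_i=\{(t,y_2)\in E\cap\gamma_i^\delta\colon\zeta_i(t)\in S_t^\kappa\},
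\]
with $\kappa$ chosen to maximize $\sum|Y_i|$. It remains to check \eqref{order}.

Let $(t,y_2)\in Y_i\cap Y_j$. Then $\zeta_i(t)$ and $\zeta_j(t)$ are joined in $S_t$ by a path of length $O(\delta+\norm{\gamma_i-\gamma_j}_{t,\ell})$. Cut it into $O(1+\delta^{-1}\norm{\gamma_i-\gamma_j}_{t,\ell})$ pieces of length at most $c\delta$. If $\zeta_u(t)$ and $\zeta_{u'}(t)$ lie on the same piece, then $\norm{\gamma_u-\gamma_{u'}}_{t,\ell}\leq c\delta$. For small $c$, Lemma \ref{lemTaylor} gives $|\gamma_u-\gamma_{u'}|\leq\delta/4$ on $[t-\ell,t+\ell]\cap I_0$, an interval of length at least $\ell$.

The radius is a continuous function on the path. So the radii that occur on one piece form an $(\ell,\delta/4)$--Knapp interval. These intervals cover everything between $r_i$ and $r_j$, and each contains at most one of $r_1,\dots,r_n$. Hence $|i-j|$ is at most the number of pieces.
\end{proof}

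\begin{proof}[Proof of Lemma \ref{lemCover}]
The constant $C_0$ of Lemma \ref{lemOrder} determines $H$, and hence $\ell_0$. Put
\[
n_0=\lceil C_2X(\log2X)^{2N}\rceil,\qquad\ell=c\lambda(\log2n_0)^{-N},
\]
with $c$ small and $C_2$ large. Since $F$ is nonempty, $\lambda\leq2|I_0|\leq2$. So $\ell\leq\min(\ell_0,|I_0|)$.

Suppose that $F$ contains $n_0$ radii that are $\ell$--separated. Choose curves with these radii and with $|E\cap\gamma_i^\delta|\geq\lambda\delta$. Lemma \ref{lemOrder} and Proposition \ref{propInc} give
\[
n_0\lambda\delta\lesssim cn_0\lambda\delta+(\log2n_0)^{2N}X\lambda\delta.
\]
For small $c$ this yields $n_0\lesssim X(\log2n_0)^{2N}\lesssim(\log C_2)^{2N}X(\log2X)^{2N}$. That is false if $C_2$ is large.

Hence $F$ has a maximal $\ell$--separated subset $\{r_i\}$ with fewer than $n_0$ points. Every point of $F$ lies in a Knapp interval together with some $r_i$, and subintervals of Knapp intervals are Knapp. So $F$ is covered by the Knapp intervals of the forms $[r,r_i]$ and $[r_i,r]$. These make up at most $2n_0$ nested families. By monotone convergence, the lemma holds with $n=2n_0$.
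\end{proof}

This completes the proofs of Theorems \ref{thmAlg} and \ref{thmSmooth}.

\section{The $L^p$ Criterion, Examples, and a Conjecture}
In this section \emph{definable} means globally subanalytic; see Appendix \ref{app}. If $\Phi$ is real analytic, then $h$ and $A(\ell,\delta)$ are definable. For rational $p\leq q$, it follows from \eqref{Ksimple} that $K_{p,q}(\delta)$ is comparable to a rational power of $\delta$. By Theorem \ref{thmAlg}, so is $\norm{M_\Phi^\delta}_{p\to q}$ if $\Phi$ is algebraic and $1<p<q$ are rational.

\begin{proof}[Proof of Theorem \ref{thmCrit}]
Differentiating $\Phi(x,(t,h(x,r;t)))=r$ gives
\[
V_{x,r,\xi}:=\partial_rh+\xi\cdot\nabla_xh=\frac{1-\xi\cdot G_{x,r}}{\partial_{y_2}\Phi},
\]
and $|\partial_{y_2}\Phi|\sim1$. Let $\mu(\ell)$ be the infimum of $\sup_I|V_{x,r,\xi}|$ over all $x,r,\xi$ and all intervals $I\subset I_0$ of length $\ell$. Then $(\mathrm C_p)$ says that $\mu(\ell)\gtrsim\ell^{p-1}$. The function $\mu$ is definable, bounded and nondecreasing. So either it vanishes for small $\ell$, or $\mu(\ell)\sim\ell^\beta$ for a rational $\beta\geq0$. This proves the last assertion, with $p_\Phi=\infty$ or $p_\Phi=1+\beta$.

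(i) By Theorems \ref{thmAlg} and \ref{thmSmooth} and \eqref{Ksimple}, it is enough to show that $(\mathrm C_p)$ implies
\begin{equation}\label{Abound}
A(\ell,\delta)\lesssim\delta\ell^{1-p}.
\end{equation}
Let $J$ be a Knapp interval, with $I$ and $\gamma_0$ as in Definition \ref{defKnapp}. Select the center $x=x(r)$ in that definition as a definable function of $r$, $I$, $\delta$ and the parameters of $\gamma_0$. It is $C^1$ in $r$ away from $O(1)$ points. Put $V_r=V_{x(r),r,x'(r)}$.

For each $t\in I$, the function $r\mapsto h(x(r),r;t)$ has derivative $V_r(t)$. It is continuous and monotone on each of $O(1)$ subintervals of $J$, and its values lie in an interval of length $2\delta$. Hence $\int_J|V_r(t)|\,dr\lesssim\delta$.

On the other hand, the set $\{t\in I\colon|V_r(t)|<c'\ell^{p-1}\}$ has $O(1)$ components. If $c'$ is small, $(\mathrm C_p)$ shows that their total length is at most $\ell/2$. So $\int_I|V_r|\,dt\gtrsim\ell^p$. Fubini's theorem gives $|J|\ell^p\lesssim\delta\ell$, which is \eqref{Abound}.

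(ii) Choose a rational $p_1$ with $p<p_1<p_\Phi$, and put
\[
\kappa(\delta)=\sup_\ell\,\ell^{p_1-1}A(\ell,\delta)/\delta.
\]
Since $\ell\leq1$, we have $\kappa(\delta)\leq K_{p,p}(\delta)^p$. Fix $\ell$ and $\mu'>\mu(\ell)$, and take $x,r,\xi,I$ with $|I|=\ell$ and $\sup_I|V_{x,r,\xi}|<\mu'$. For small $\delta$, the curves $\gamma_{x+\theta\xi,r+\theta}$ with $0\leq\theta\leq\delta/\mu'$ are within $\delta$ of $\gamma_{x,r}$ on $I$. Thus $\liminf_{\delta\to0}\kappa(\delta)\geq\ell^{p_1-1}/\mu'$. As $(\mathrm C_{p_1})$ fails, it follows that $\kappa(\delta)\to\infty$. Since $\kappa$ is definable, $\kappa(\delta)\gtrsim\delta^{-c}$ for some $c>0$. Now apply \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corL3}]
Only \eqref{KWbound} remains. By H\"older's inequality we may take $q=2p'$, and then $p<3$ means $p<q$. Condition $(\mathrm C_3)$ and \eqref{Abound} give $\ell^2A(\ell,\delta)\lesssim\delta$. So $K_{p,q}(\delta)\lesssim\delta^{1/q-1/p}=\delta^{-\frac12(\frac3p-1)}$, and \eqref{offdiag} applies.
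\end{proof}

\begin{example}[Cinematic curvature]\label{exCin}
Let $d=2$, and let $\partial$ denote differentiation in $y$ along a fixed unit vector orthogonal to $\nabla_y\Phi(a,b)$. The condition used in \cite{KW,Z1} is that the vectors
\[
\nabla_x\partial\Phi,\qquad\nabla_x\partial\big(\partial\Phi/|\nabla_y\Phi|\big)
\]
are linearly independent at $(a,b)$. If the level curve is parametrized by arclength, the first vector is $G'$, and the second is $G''/|\nabla_y\Phi|$ plus a multiple of $G'$. So the condition says that $G'$ and $G''$ are independent. This does not depend on the parametrization, and it holds uniformly if $U,R,I_0$ are small.

The function $g=1-\xi\cdot G_{x,r}$ then satisfies $|g|+|g'|+|g''|\gtrsim1+|\xi|$ and $|g'''|\lesssim|\xi|$. By Taylor's theorem, $\sup_I|g|\gtrsim|I|^2$ for short intervals, and hence for all intervals. Thus $(\mathrm C_3)$ holds.
\end{example}

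\begin{example}[Vanishing curvature]\label{exFlat}
Let $\Phi(x,y)=y_2-x_1y_1-x_2y_1^m$ near the origin, with $m\geq3$. Here $G(t)=-(t,t^m)$, so $\det(G',G'')$ vanishes to order $m-2$ at $t=0$. However, every $g=1+\xi_1t+\xi_2t^m$ satisfies $g-tg'+t^2g''/m=1$. Markov's inequality for polynomials gives $1\lesssim|I|^{-2}\sup_I|g|$. So $(\mathrm C_3)$ holds, and with it the $L^3$ estimate.
\end{example}

\begin{example}[A logarithmic loss]\label{exLog}
Let $\Phi(x,y)=(y_2-x)/(1+y_1^m)$ with $m\geq1$, and take $U=R=(-1,1)$ and $I_0=[-\frac1{10},\frac1{10}]$. Then $h=x+r+rt^m$. The function $V_{x,r,\xi}=1+\xi+t^m$ is monic of degree $m$. So $(\mathrm C_p)$ holds with $p=m+1$, and $K_{p,p}(\delta)\lesssim1$.

Let $f(t,y_2)=1/t$ on $\{\delta^{1/m}\leq t\leq\frac1{10},\ |y_2|\leq2t^m\}$, and let $f=0$ elsewhere. For small $\delta$ we have $\norm f_p^p\sim\log(1/\delta)$. Taking $x=-r$ gives $M_\Phi^\delta f\gtrsim\log(1/\delta)$ on $R$. Hence $\norm{M_\Phi^\delta}_{p\to p}\gtrsim(\log1/\delta)^{1-1/p}$.
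\end{example}

We expect this to be the largest possible loss.

\begin{conjecture}\label{conj}
For algebraic $\Phi$ satisfying \eqref{grad} and $1<p<\infty$,
\[
\norm{M_\Phi^\delta}_{p\to p}\leq C(\log1/\delta)^{1-1/p}K_{p,p}(\delta).
\]
\end{conjecture}

Our argument does not prove this. Lemma \ref{lemType} has no logarithmic loss, but Proposition \ref{propInc} applies it to each type separately and adds the results.

\appendix
\section{Real Algebraic Geometry}\label{app}
A semi-algebraic set has \emph{complexity} at most $B$ if it is a Boolean combination of at most $B$ polynomial equations and inequalities of degree at most $B$. We use the following standard facts \cite{BCR}.
\begin{itemize}
\item A set defined by a first order formula of bounded length from sets of bounded complexity has bounded complexity, whatever real constants appear (Tarski--Seidenberg). This applies to projections and to graphs of derivatives.
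\item A subset of $\RR$ of bounded complexity has $O(1)$ components.
\item A smooth semi-algebraic function on an open set is real analytic.
\end{itemize}

\begin{lemma}\label{lemBez}
Let $\zeta\colon I\to\RR^k$ be a smooth semi-algebraic function of bounded complexity on an interval, and let $P$ be a polynomial of degree at most $D$, where $D\geq1$. Then $P(t,\zeta(t))$ either vanishes identically or has $O(D)$ zeros.
\end{lemma}
\begin{proof}
We may assume that $I$ is open. Each coordinate satisfies a nontrivial polynomial equation $Q_j(t,\zeta_j(t))=0$ of bounded degree. Since $\zeta_j$ is analytic, we may take $Q_j$ irreducible over $\mathbb C$, and it must involve the second variable. The complex variety $\{Q_1=\dots=Q_k=0\}$ then has finite fibers over $t$, so it is a curve, and its degree is bounded. By analyticity, the graph of $\zeta$ lies in one irreducible component. Apply B\'ezout's theorem to that component.
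\end{proof}

\begin{theorem}[Polynomial partitioning; {\cite[Theorem 1.4]{G2}}, after \cite{GK}]\label{thmPart}
Let $W\in L^1(\RR^n)$ be nonnegative and not almost everywhere zero, and let $D\geq1$. There is a polynomial $P\neq0$ of degree at most $D$ such that $\{P\neq0\}$ is a disjoint union of $\sim_nD^n$ open sets, on each of which $W$ has the same integral.
\end{theorem}

A set is \emph{$C$--quasi-convex} if any two of its points $\zeta,\zeta'$ are joined within the set by a path of length at most $C|\zeta-\zeta'|$.

\begin{theorem}[Kurdyka and Parusi\'nski \cite{KP}]\label{thmKP}
Every semi-algebraic set $S\subset\RR^m\times\RR^n$ is a finite disjoint union of semi-algebraic sets $S^\kappa$ such that every fiber $S_t^\kappa\subset\RR^n$, $t\in\RR^m$, is $C$--quasi-convex, with $C$ independent of $t$.
\end{theorem}

The constant $C$ and the number of pieces can be bounded in terms of $m$, $n$ and the complexity of $S$. To see this, treat the coefficients of the defining polynomials as additional parameters.

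Finally, the globally subanalytic sets \cite{vdD,vdDM} form an o-minimal structure. It contains the semi-algebraic sets and the graphs of analytic functions restricted to compact boxes, and it is closed under first order definitions. We use the following properties.
\begin{itemize}
\item A definable family of nonempty sets has a definable selection.
\item The members of a definable family have a bounded number of components.
\item For a definable family of functions of one variable, each domain splits into a bounded number of points and intervals, on which the function is $C^1$ and monotone.
\item A definable function of $\delta$ either vanishes for small $\delta>0$, or is asymptotic as $\delta\to0$ to $c\delta^\alpha$ with $c\neq0$ and $\alpha\in\mathbb Q$.
\end{itemize}

\end{document}
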